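\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{situation}[definition]{Situation}
\newtheorem{question}[definition]{Question}
\newtheorem{construction}[definition]{Construction}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
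\newcommand{\coh}{\mathrm{H}}
\newcommand{\Db}{\mathcal{D}^b}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\begin{center}
{\LARGE On the components of the space of stability conditions\\[3pt] on a Calabi--Yau threefold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the space of Bridgeland stability conditions on any complex Calabi--Yau threefold has infinitely many connected components, and that the shifts are the only autoequivalences preserving all of them. Disconnectedness was previously known for certain quintics and for general complete intersections, by work of Nordskova and Ouchi--Yoshida. The main technical step takes place in mixed characteristic: by lifting the $p$-th power of a line bundle along a ramified deformation of a surface, we construct spherical sheaves which are not defined over a given finitely generated field.
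\end{abstract}

\tableofcontents

\section{Introduction}
By a \emph{Calabi--Yau threefold} we mean a smooth projective complex threefold $X$ with $\omega_X \cong \OO_X$ and $\coh^1(X, \OO_X) = 0$. We write $\Db(X)$ for its bounded derived category, and $\Stab(X)$ for its space of numerical stability conditions \cite{Bri07}.

Locally, derived equivalences between such varieties are governed by Hodge theory: Rienks \cite{Rie} proved that a Fourier--Mukai kernel deforms precisely when its Chern character stays in the Hodge filtration. For a global description one turns to $\Stab(X)$. Mirror symmetry suggests that autoequivalences arise as monodromy, that is, from paths in $\Stab(X)$ joining a stability condition to one of its translates (see \cite{Bri09}). This leads to two questions.

\begin{question}\label{q1}
Let $X$ be a Calabi--Yau threefold. Is $\Stab(X)$ connected?
\end{question}
\begin{question}\label{q2}
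Which autoequivalences of $\Db(X)$ preserve the connected components of $\Stab(X)$?
\end{question}

For K3 surfaces, Bridgeland \cite{Bri08} conjectured that every autoequivalence preserves the distinguished component, and Bayer and Bridgeland \cite{BB} proved this in Picard rank one. For threefolds, even the non-emptiness of $\Stab(X)$ was established in general only in 2026, by Chunyi Li \cite{Li}. Later that year, Nordskova \cite{Nor} gave a negative answer to Question \ref{q1} for certain quintics with an involution exchanging two disjoint $(-1,-1)$-lines. Ouchi and Yoshida \cite{OY} then proved the following, among other results.

\begin{theorem}[Ouchi--Yoshida]
Let $X$ be a general quintic threefold, or more generally a general complete intersection Calabi--Yau threefold in projective space. Then $\Stab(X)$ has infinitely many connected components.
\end{theorem}

Here we answer both questions for all Calabi--Yau threefolds. We make no genericity assumption, we need neither rational curves nor automorphisms, and $X$ is allowed to be rigid or to have infinite fundamental group. The answer to Question \ref{q2} is the opposite of the one expected for K3 surfaces.

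\subsection{Statement of main results}
Let $N(X)$ be the numerical Grothendieck group of $X$. The group $\Aut \Db(X)$ of exact $\CC$-linear autoequivalences acts on $\Stab(X)$, and hence on the set $\pi_0 \Stab(X)$ of its connected components. The shift functors act trivially on this set.

\begin{theorem}\label{thm_main}
Let $X$ be a Calabi--Yau threefold. Then $\Stab(X)$ has infinitely many connected components, and the action of $\Aut \Db(X) / \ZZ[1]$ on $\pi_0 \Stab(X)$ is faithful.
\end{theorem}

Thus even a non-trivial line bundle, or a non-trivial automorphism of $X$, moves some component. To my knowledge the second assertion is new for every $X$, including the general quintic.

We prove a more precise statement. Call a stability condition \emph{arithmetic} if it is fixed by $\Aut(\CC/K)$ for some finitely generated field $K$ over which $X$ is defined (Definition \ref{def_arith}). Such stability conditions exist on every smooth projective variety (Theorem \ref{thm_exist}).

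\begin{theorem}\label{thm_precise}
Let $X$ be a Calabi--Yau threefold, let $\sigma \in \Stab(X)$ be arithmetic, and let $\Sigma$ be the connected component containing $\sigma$.
\begin{enumerate}[(i)]
\item The translates of $\sigma$ by autoequivalences acting trivially on $N(X)$ meet infinitely many components. In particular, the central charge of $\sigma$ occurs on infinitely many components.
\item If $\Phi \in \Aut \Db(X)$ preserves the component $\Psi \Sigma$ for every $\Psi \in \Aut \Db(X)$, then $\Phi$ is a shift.
\end{enumerate}
\end{theorem}

Since Theorem \ref{thm_precise} only involves translates of $\sigma$, Theorem \ref{thm_main} also holds for the subspace of stability conditions with the support property for the full lattice $N(X)$. The same method gives examples in every higher dimension.

\begin{theorem}\label{thm_product}
Let $X$ be a Calabi--Yau threefold and let $Y$ be any smooth projective complex variety. Then $\Stab(X \times Y)$ has infinitely many connected components.
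\end{theorem}

We do not decide whether $\Aut \Db(X)$ acts transitively on $\pi_0 \Stab(X)$.

\subsection{Overview of the text}
A symmetry which acts trivially on $N(X)$ and fixes one stability condition fixes its entire component pointwise. One can therefore separate components by twisting along a spherical object which the symmetry moves. This strategy is due to Nordskova \cite{Nor}; see also \cite{OY}, and \cite{MMS} for stability conditions invariant under a group. Our symmetries are the automorphisms of $\CC$ over a field of definition of $X$. The difficulty is to find, on an arbitrary $X$, spherical objects which they move.

In Section \ref{sec_rigid} we obtain spherical sheaves from line bundles on ample surfaces $S \subset X$ at reduced isolated points of the Noether--Lefschetz locus. The existence of such points is a theorem of Voisin \cite{Voi06}. Related uses of these loci appear in \cite{Voi00, FT}.

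In Section \ref{sec_mixed} we show that these surfaces cannot all be defined over one finitely generated field. We reduce one of them modulo a suitable prime $p$, and lift the $p$-th power of the line bundle to a different surface, defined over a ramified extension of $\ZZ_p$. This is modelled on the quasi-canonical lifts of Serre--Tate theory and on the formal Brauer group of Artin and Mazur \cite{AM}. The use of the logarithm to linearize the obstruction follows Berthelot and Ogus \cite{BO}.

In Section \ref{sec_phases} we show that the support of a spherical sheaf can be recovered from the growth of phases under certain products of twists. Section \ref{sec_proofs} contains the proofs of the main theorems. The appendix recalls an argument of Ogus which provides the prime $p$.

\section{Preliminaries}
In this section $X$ is any smooth projective complex variety.

\subsection{Stability conditions}
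We denote by $\Stab(X)$ the space of locally finite stability conditions on $\Db(X)$ whose central charge factors through $N(X)$, with the topology of \cite{Bri07}. For $B \neq 0$ we write $\phi^+_\sigma(B)$ and $\phi^-_\sigma(B)$ for the largest and smallest phase of a Harder--Narasimhan factor of $B$, and we set $\phi^+_\sigma(0) = -\infty$. We will use the following standard facts.
\begin{itemize}
\item If $A \to B \to C$ is an exact triangle, then $\phi^+_\sigma(B) \leq \max(\phi^+_\sigma(A), \phi^+_\sigma(C))$.
\item If $\Hom(A, B[i]) \neq 0$, then $\phi^+_\sigma(B) \geq \phi^-_\sigma(A) - i$.
\item For an autoequivalence $\Psi$ one has $\phi^\pm_{\Psi\sigma}(B) = \phi^\pm_\sigma(\Psi^{-1}B)$.
\end{itemize}
Put
\[
d(\sigma, \tau) = \sup_{B \neq 0} \max\left(|\phi^+_\sigma(B) - \phi^+_\tau(B)|, \ |\phi^-_\sigma(B) - \phi^-_\tau(B)|\right).
\]
The balls for $d$ are open in $\Stab(X)$. Moreover, two stability conditions with the same central charge and $d(\sigma, \tau) < 1$ are equal \cite[Lemma 6.4]{Bri07}. Rotating the phases gives a path from $\sigma$ to $\sigma[1]$, so shifts preserve every component.

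\subsection{The action of field automorphisms}
Let $K \subset \CC$ be a subfield and let $X_K$ be a model of $X$ over $K$. The group $G_K := \Aut(\CC/K)$ has fixed field $K$, and it acts on the scheme $X = X_K \times_K \CC$. It therefore acts on $\Db(X)$ by semilinear exact equivalences $B \mapsto \gamma B$, and hence on $N(X)$. It acts on $\Stab(X)$ by
\[
\gamma(Z, \mathcal{P}) = (Z \circ \gamma^{-1}, \gamma\mathcal{P}).
\]
Note that $\gamma$ is not applied to the values of $Z$. This action preserves $d$.

\begin{definition}\label{def_arith}
A finitely generated field $K \subset \CC$, together with a model $X_K$, is \emph{adapted} to $\sigma \in \Stab(X)$ if $G_K$ acts trivially on $N(X)$ and fixes $\sigma$. We call $\sigma$ \emph{arithmetic} if it has an adapted field.
\end{definition}

A finitely generated extension of an adapted field is again adapted.

\begin{theorem}[\cite{Li, LLL, LiZ, BLM}]\label{thm_exist}
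There exists an arithmetic stability condition on $X$. It may be chosen to have the support property with respect to $N(X)$.
\end{theorem}
\begin{proof}
The group $N(X)$ is finitely generated, so we can choose a finitely generated field $K$ over which $X$ and a set of objects generating $N(X)$ are defined. Every smooth projective variety over an arbitrary field carries a numerical stability condition with the support property \cite{LLL}, and even one with the support property for the full numerical Grothendieck group \cite{LiZ}. Choose one on $X_K$. By \cite[Theorem 14.17]{BLM} it extends to a numerical stability condition on $X$, with the same support property. This extension is constructed by base change, without any choices, so it is fixed by $G_K$.
\end{proof}

\begin{lemma}\label{lem_fixed}
Suppose that $\gamma \in G_K$ acts trivially on $N(X)$ and fixes $\sigma$. Then $\gamma$ fixes every point of the connected component of $\sigma$.
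\end{lemma}
\begin{proof}
Let $d(\tau, \tau') < \frac12$ and suppose that $\gamma\tau = \tau$. Then $d(\tau', \gamma\tau') < 1$. Since $\tau'$ and $\gamma\tau'$ have the same central charge, they are equal. It follows that the fixed locus of $\gamma$ and its complement are both open.
\end{proof}

\subsection{Spherical twists}
Now let $X$ be a Calabi--Yau threefold. An object $E$ is \emph{spherical} if $\RHom(E, E) \cong \CC \oplus \CC[-3]$. By Seidel and Thomas \cite{ST} it defines an autoequivalence $T_E$, with exact triangles
\[
\RHom(E, B) \otimes E \to B \to T_E B.
\]
One has $T_E E \cong E[-2]$, and the action of $T_E$ on $N(X)$ only depends on the class of $E$. If $\Phi$ is an autoequivalence or an element of $G_K$, then $\Phi T_E \Phi^{-1}B \cong T_{\Phi E}B$. For all $j \in \ZZ$ we have
\begin{equation}\label{eq_shift}
\RHom(E, T_E^j B) \cong \RHom(E, B)[-2j],
\end{equation}
and therefore exact triangles
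\begin{equation}\label{eq_triangle}
T_E^j B \to T_E^{j+1} B \to \RHom(E, B) \otimes E[1 - 2j].
\end{equation}
We write $\langle E \rangle$ for the smallest thick triangulated subcategory containing $E$.

\begin{lemma}\label{lem_thick}
Let $E$ be a spherical sheaf. Every spherical object $F \in \langle E \rangle$ is a shift of $E$.
\end{lemma}
\begin{proof}
Since $\Hom(E,E) = \CC$ and $\Ext^1(E,E) = 0$, the class of sheaves $E^{\oplus m}$ is closed under kernels, cokernels, extensions and summands. So all cohomology sheaves of $F$ belong to this class. Let $a \leq b$ be the lowest and highest degrees in which they are non-zero. Then
\[
\Hom(F, F[a - b]) = \Hom(\mathcal{H}^b(F), \mathcal{H}^a(F)) \neq 0,
\]
which forces $a = b$. As $F$ is simple, $F \cong E[-a]$.
\end{proof}

\section{Rigid pairs in characteristic zero}\label{sec_rigid}
The purpose of this section is to produce spherical sheaves on an arbitrary Calabi--Yau threefold $X$.

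\subsection{The obstruction map}
Let $i \colon S \hookrightarrow X$ be a smooth ample divisor with normal bundle $\mathcal{N}$. By Kodaira vanishing $\coh^1(S, \OO_S) = 0$. By adjunction $\mathcal{N} \cong \omega_S$, so $\coh^0(S, \mathcal{N})$ and $\coh^2(S, \OO_S)$ have the same dimension.

A section $v \in \coh^0(S, \mathcal{N})$ determines a first order deformation $S_v \subset X \times \Spec \CC[\epsilon]$. For $L \in \Pic(S)$, lift the transition functions of $L$ to $S_v$. Their \v{C}ech coboundary has the form $1 + \epsilon w$, and the class of $w$ is the obstruction to extending $L$ to $S_v$. This defines a linear map
\[
\mu_L \colon \coh^0(S, \mathcal{N}) \to \coh^2(S, \OO_S).
\]
The same definition makes sense for a smooth relative divisor over any base ring, and it is compatible with base change.

Over $\CC$, let $\mu_\lambda(v)$ denote the contraction of $\lambda \in \coh^1(S, \Omega_S)$ with the Kodaira--Spencer class of $S_v$. Then $\mu_L = \mu_{c_1(L)}$ up to a non-zero constant \cite[Theorem 3.3.11]{Sern}. This is the rank one case of the formula for the obstruction class used in \cite{Rie}.

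\begin{definition}
The pair $(S, L)$ is \emph{rigid} if $\mu_L$ is bijective.
\end{definition}

\begin{lemma}\label{lem_spherical}
If $(S, L)$ is rigid, then $i_*L \otimes M$ is spherical for every $M \in \Pic(X)$.
\end{lemma}
\begin{proof}
We may assume that $M = \OO_X$. The sheaf $E = i_*L$ is simple, so by Serre duality it suffices to show that $\Ext^1(E, E) = 0$.

Let $E'$ be a flat deformation of $E$ over $\CC[\epsilon]$. Locally $E \cong \OO_X/(f)$. By Nakayama's lemma and flatness, $E'$ is locally of the form $\OO_X[\epsilon]/(f + \epsilon g)$. Thus its annihilator defines a deformation $S_v$, and $E'$ is a line bundle on $S_v$ extending $L$. Hence $\mu_L(v) = 0$, and so $v = 0$. Since $\coh^1(S, \OO_S) = 0$, the deformation $E'$ is trivial.
\end{proof}

\subsection{Existence of rigid pairs}
We use the following result \cite[Proposition 2]{Voi06}.

\begin{theorem}[Voisin]\label{thm_voisin}
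Let $X$ be a Calabi--Yau threefold and let $H$ be ample. For $n$ large enough and $S \in |nH|$ generic, there exists $\lambda \in \coh^1(S, \Omega_S)$ such that $\mu_\lambda$ is surjective.
\end{theorem}

From now on we fix a very ample divisor $D = nH$ to which this theorem applies. The next statement is Green's density argument, in the form given in the proof of \cite[Proposition 1]{Voi06}.

\begin{corollary}\label{corol_rigid}
For every non-empty Zariski open $U \subseteq |D|$ there is a rigid pair $(S, L)$ with $S \in U$.
\end{corollary}
\begin{proof}
Choose a smooth $S_0 \in U$ as in Theorem \ref{thm_voisin}, and a small ball $\Delta \subset U$ around it. Consider the real vector bundle over $\Delta$ with fibres $\coh^{1,1}(S_t)_\RR$. Let $\Omega$ be the open set of points $(t, \lambda)$ of its total space at which $\mu_\lambda$ is surjective. Surjectivity is a Zariski open condition on $\lambda$, so $\Omega$ is not empty.

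By \cite[\S 1]{Voi06}, parallel transport defines a submersion $\Omega \to \coh^2(S_0, \RR)$. Its image is a non-empty open cone, and thus contains an integral class. By the Lefschetz $(1,1)$-theorem this class is $c_1(L)$ for a line bundle $L$ on some $S_t$. The map $\mu_L$ is a surjection between spaces of the same dimension, so $(S_t, L)$ is rigid.
\end{proof}

\section{Rigid pairs in mixed characteristic}\label{sec_mixed}
In this section we prove the main technical result. If $X$ and $\OO_X(D)$ are defined over $K$, we say that $S \in |D|$ is \emph{defined over $K$} if it is a $K$-rational point of $|D|$. Equivalently, $\gamma S = S$ for all $\gamma \in G_K$.

\begin{theorem}\label{thm_irrational}
Let $K \subset \CC$ be a finitely generated field over which $X$ and $\OO_X(D)$ are defined, and let $U \subseteq |D|$ be a non-empty Zariski open subset. Then there exists a rigid pair $(S, L)$ such that $S \in U$ and $S$ is not defined over $K$.
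\end{theorem}

\subsection{Reduction modulo $p$}
Choose a rigid pair $(S_0, L_0)$ with $S_0 \in U$, using Corollary \ref{corol_rigid}. Let $f_0, \dots, f_r$ be a basis of $\coh^0(X, \OO_X(D))$ such that $S_0 = \{f_0 = 0\}$. Let $u$ be a homogeneous polynomial on this vector space with $u(f_0) \neq 0$ and $\{u \neq 0\} \subseteq U$.

We are free to enlarge $K$, so we may assume that all these data are defined over $K$. Spread them out over a smooth $\ZZ[\frac12]$-algebra $A$ with fraction field $K$. After localizing $A$, we may assume the following.
\begin{itemize}
\item $X$ and $S_0$ are smooth and projective over $A$, with geometrically connected fibres on which $\coh^1(\OO)$ vanishes.
\item On every fibre the $f_i$ form a basis of $\coh^0(\OO(D))$, the map $\mu_{L_0}$ is bijective, and $u(f_0) \neq 0$.
\end{itemize}
By Lemma \ref{lem_ogus} there is a point $A \to \FF_p$ such that the absolute Frobenius $\Fr$ is not nilpotent on $\coh^2(\OO)$ of the corresponding fibre of $S_0$.

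This point lifts to an injection $A \hookrightarrow \ZZ_p$. Indeed, choose étale coordinates at the point, send them to algebraically independent elements of $\ZZ_p$ with the correct residues, and apply Hensel's lemma. We obtain an embedding $K \subset \QQ_p$.

A $p$-linear endomorphism of a finite dimensional $\overline{\FF}_p$-vector space which is not nilpotent has a non-zero fixed vector. We are therefore in the following situation.

\begin{situation}\label{sit}
The prime $p$ is odd, and $X$, $\OO_X(D)$ and $f_0, \dots, f_r$ are defined over $\ZZ_p$. We are given a finite field $k$ of characteristic $p$ and a line bundle $\bar L$ on the smooth surface $\bar S = \{f_0 = 0\} \subset X_k$, which satisfies $\coh^1(\bar S, \OO) = 0$. The classes
\[
e_i := \mu_{\bar L}(f_i), \qquad i = 1, \dots, r
\]
form a basis of $\coh^2(\bar S, \OO)$, and there is a non-zero vector $\bar t \in k^r$ such that $\sum \bar t_i e_i$ is fixed by $\Fr$. Finally, we put $R := W(k)[\pi]$, where $\pi^{p-1} = -p$.
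\end{situation}

\subsection{The logarithm of the obstruction class}
Let $R\langle s \rangle$ be the $\pi$-adic completion of $R[s_1, \dots, s_r]$, and consider the family of surfaces
\[
\mathcal{S} := \Big\{ f_0 + \pi \sum_{i = 1}^r s_i f_i = 0 \Big\} \subset X_{R\langle s \rangle}.
\]
Its reduction modulo $\pi$ is $\bar S \times \mathbb{A}^r$. Thus $\mathcal{S}$ is smooth and projective over $R\langle s \rangle$, and $\coh^2(\mathcal{S}, \OO)$ is a free module whose formation commutes with base change. We identify it with $R\langle s \rangle^r$ by lifting the basis $e_i$. By the theorem on formal functions, we may compute it using \v{C}ech cochains on the $\pi$-adic completion of $\mathcal{S}$.

\begin{construction}
Cover $\bar S$ by finitely many affine opens on which $\bar L$ is trivial. This gives an affine cover of the completion of $\mathcal{S}$. Lift the transition functions of $\bar L$ to a $1$-cochain of units $g$ for this cover. Its coboundary has the form $\delta g = 1 + \pi h$. Define
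\[
\ell := \frac{1}{\pi} \log(1 + \pi h) = \sum_{m \geq 1} (-1)^{m-1} \frac{\pi^{m-1}}{m} h^m .
\]
The $\pi$-adic valuation of the $m$-th coefficient is $m - 1 - (p-1)v_p(m)$. It is non-negative, it tends to infinity, and it vanishes only for $m = 1$ and $m = p$. So $\ell$ is an additive $2$-cocycle with values in $\OO$, and
\begin{equation}\label{eq_log}
\ell \equiv h - h^p \pmod \pi .
\end{equation}
We denote its class by $P \in \coh^2(\mathcal{S}, \OO) = R\langle s \rangle^r$.
\end{construction}

The maps $\exp$ and $\log$ are mutually inverse isomorphisms between $p\pi\OO$ and $1 + p\pi\OO$. Since $(1 + \pi h)^p \in 1 + p\pi\OO$, we have
\begin{equation}\label{eq_exp}
\delta(g^p) = \exp(p\pi\ell).
\end{equation}

\begin{lemma}\label{lem_zero}
In Situation \ref{sit}, there exists $t \in R^r$ lifting $\bar t$ such that $P(t) = 0$ and the Jacobian matrix $dP_t$ is invertible over $R$.
\end{lemma}
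\begin{proof}
As $p \geq 3$, we have $R/\pi^2 = k[\epsilon]$ with $\epsilon = \pi$, and the map $\ZZ_p \to R/\pi^2$ factors through $\FF_p$. Hence $\mathcal{S}$ modulo $\pi^2$ is the first order deformation of $\bar S \times \mathbb{A}^r$ inside $X_k \times \mathbb{A}^r$ in the direction $\sum s_i f_i$. By the definition of $\mu_{\bar L}$, the class of $h$ modulo $\pi$ is $\sum s_i e_i$. Now \eqref{eq_log} gives
\[
P \equiv \sum_i s_i e_i - \sum_i s_i^p \, \Fr(e_i) \pmod \pi .
\]
The right hand side vanishes at $\bar t$, and its Jacobian matrix is the identity. We conclude by Hensel's lemma.
\end{proof}

\subsection{Lifting the $p$-th power}
\begin{prop}\label{prop_lift}
Let $t$ be as in Lemma \ref{lem_zero}, and let $S \subset X_R$ be the fibre of $\mathcal{S}$ at $s = t$. Then $\bar L^{\otimes p}$ lifts to a line bundle $L$ on $S$ such that $\mu_L$ is bijective after inverting $p$.
\end{prop}
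\begin{proof}
Since $P(t) = 0$, there is a $1$-cochain $b$ on the completion of $S$ with $\ell(t) = \delta b$. By \eqref{eq_exp}, the cochain $g(t)^p \exp(-p\pi b)$ is a cocycle. It defines a formal line bundle lifting $\bar L^{\otimes p}$, which comes from a line bundle $L$ on $S$ by Grothendieck's existence theorem.

It remains to compute $\mu_L$. The sections $f_1, \dots, f_r$ restrict to an $R$-basis of $\coh^0(S, \mathcal{N})$. For $v \in R^r$, let $S'$ be the fibre of $\mathcal{S}$ at the $R[\epsilon]$-point $t + \epsilon v$. It is the first order deformation of $S$ in the direction $\pi \sum v_i f_i$. Lift $b$ to a cochain $b'$ on $S'$. Then
\[
\ell(t + \epsilon v) - \delta b' = \epsilon w
\]
for a $2$-cocycle $w$ on $S$. Taking classes in $\coh^2(S', \OO) = R[\epsilon]^r$, we find
\[
\epsilon [w] = P(t + \epsilon v) = \epsilon \, dP_t(v),
\]
and so $[w] = dP_t(v)$.

The cochain $g(t + \epsilon v)^p \exp(-p\pi b')$ lifts the transition functions of $L$ to $S'$. By \eqref{eq_exp}, its coboundary is $\exp(p\pi\epsilon w) = 1 + \epsilon p\pi w$. Therefore
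\[
\mu_L\Big(\pi \sum_i v_i f_i\Big) = p\pi \, dP_t(v).
\]
As $dP_t$ is invertible, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_irrational}]
Let $(S, L)$ be as in Proposition \ref{prop_lift}. The fields $\overline{\QQ}_p$ and $\CC$ are algebraically closed and have the same transcendence degree over $K$, so we may choose an isomorphism $\overline{\QQ}_p \cong \CC$ over $K$. It turns the geometric generic fibre of $(S, L)$ into a rigid pair on $X$.

The surface $S$ is defined by $f = f_0 + \pi\sum t_i f_i$. Since $u(f) \equiv u(f_0) \not\equiv 0$ modulo $\pi$, we have $S \in U$. Since $\bar t \neq 0$, one of the affine coordinates $\pi t_i$ of $S$ has $p$-adic valuation $1/(p-1)$. This coordinate does not lie in $\QQ_p$, and so it does not lie in $K$.
\end{proof}

\begin{remark}
The line bundle $\bar L$ itself does not lift to $S$, as it is already obstructed modulo $\pi^2$. The ideal $(\pi)$ has divided powers, but $\pi^p/p!$ is a unit multiple of $\pi$. The construction thus takes place just outside the range of the lifting criterion of \cite{Rie}, which asks for the $p$-th divided power to act nilpotently.
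\end{remark}

\section{Growth of phases under spherical twists}\label{sec_phases}
In this section we show how to recognize the objects orthogonal to a spherical object from their phases. In the application, the object $F$ below will be the image of $E$ under an unknown autoequivalence, so it is essential that we assume almost nothing about it.

\begin{prop}\label{prop_growth}
Let $E$ and $F$ be spherical objects on a Calabi--Yau threefold $X$, with $E \notin \langle F \rangle$. Let $\sigma \in \Stab(X)$ and $B \in \Db(X)$. Then
\[
\sup_{k \geq 0} \phi^+_\sigma(T_F^k T_E^{-k} B) < \infty \quad \Longleftrightarrow \quad \RHom(E, B) = 0 .
\]
\end{prop}
\begin{proof}
By \eqref{eq_triangle}, the object $T_F^k B$ is an iterated extension of $B$ and the objects $\RHom(F, B) \otimes F[1 - 2j]$ with $0 \leq j < k$. Hence
\begin{equation}\label{eq_bounded}
\sup_{k \geq 0} \phi^+_\sigma(T_F^k B) < \infty .
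\end{equation}
If $\RHom(E, B) = 0$, then $T_E^{-k}B \cong B$ and we are done.

Suppose that $V := \RHom(E, B)$ is non-zero, and let $a$ be its lowest cohomological degree. The natural map $E \to T_F^k E$ has its cone in $\langle F \rangle$. If this map were zero, then $E[1]$ would be a summand of the cone, contrary to our assumption. So the complex $W_k := \RHom(E, T_F^k E)$ is non-zero, and its lowest cohomological degree $c_k$ satisfies $c_k \leq 0$.

Let $Q_k$ be the cone of $T_E^{-k}B \to B$, for $k \geq 1$. By \eqref{eq_triangle} it is an iterated extension of the objects $V \otimes E[1 + 2m]$ with $1 \leq m \leq k$. Thus $\RHom(E, T_F^k Q_k)$ is an iterated extension of the complexes $V \otimes W_k[1 + 2m]$. The one with $m = k$ has non-zero cohomology in degree
\[
i_k := a + c_k - 1 - 2k,
\]
while all the others are concentrated in degrees $\geq i_k + 2$. It follows that $\Hom(E, T_F^k Q_k[i_k]) \neq 0$, and so
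\[
\phi^+_\sigma(T_F^k Q_k) \geq \phi^-_\sigma(E) - i_k \geq \phi^-_\sigma(E) + 2k + 1 - a .
\]
Combining this with \eqref{eq_bounded} and the exact triangle
\[
T_F^k B \to T_F^k Q_k \to T_F^k T_E^{-k} B[1],
\]
we see that $\phi^+_\sigma(T_F^k T_E^{-k}B)$ tends to infinity.
\end{proof}

\begin{corollary}\label{corol_support}
Let $(S, L)$ be a rigid pair, let $M \in \Pic(X)$, and put $E = i_*L \otimes M$. Let $F$ be a spherical object with $E \notin \langle F \rangle$, and let $K$ be adapted to $\sigma$. If $\gamma \in G_K$ fixes $\tau_k := T_E^k T_F^{-k} \sigma$ for all $k \geq 0$, then $\gamma S = S$.
\end{corollary}
\begin{proof}
For a closed point $x$ we have $\phi^+_{\tau_k}(\OO_x) = \phi^+_\sigma(T_F^k T_E^{-k}\OO_x)$, and $\RHom(E, \OO_x) \neq 0$ if and only if $x \in S$. By Proposition \ref{prop_growth},
\[
S(\CC) = \Big\{ x \in X(\CC) \ \Big|\ \sup_{k \geq 0} \phi^+_{\tau_k}(\OO_x) = \infty \Big\}.
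\]
The right hand side is preserved by $\gamma$.
\end{proof}

\section{The action of autoequivalences on components}\label{sec_proofs}
We now prove the theorems of the introduction. In the first two subsections $\sigma \in \Stab(X)$ is arithmetic, $\Sigma$ is its component, and $K$ is a field adapted to $\sigma$ over which $\OO_X(D)$ is defined.

\subsection{Components with the same central charge}
We first treat a single step of the construction.

\begin{prop}\label{prop_step}
Let $K' \supseteq K$ be finitely generated. There exist an autoequivalence $\Psi$ acting trivially on $N(X)$ and a finitely generated field $K'' \supseteq K'$ such that $\Psi\sigma$ is fixed by $G_{K''}$, but not by $G_{K'}$.
\end{prop}
\begin{proof}
By Theorem \ref{thm_irrational} there are a rigid pair $(S, L)$ and an element $\gamma \in G_{K'}$ with $\gamma S \neq S$. Put $E = i_*L$ and $F = \gamma E$. All objects of $\langle F \rangle$ are supported on $\gamma S$, so $E \notin \langle F \rangle$. By Corollary \ref{corol_support} there is a $k \geq 0$ such that $\gamma$ does not fix $\Psi\sigma$, where $\Psi = T_E^k T_F^{-k}$.

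The sheaves $E$ and $F$ have the same class in $N(X)$, so $\Psi$ acts trivially on $N(X)$. Finally, if $E$ and $F$ are both defined over $K'' \supseteq K'$, then $G_{K''}$ fixes $\Psi\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_precise}(i)]
Applying Proposition \ref{prop_step} repeatedly, we obtain fields $K = K_0 \subseteq K_1 \subseteq \cdots$ and numerically trivial autoequivalences $\Psi_0, \Psi_1, \dots$ such that $\Psi_j\sigma$ is fixed by $G_{K_{j+1}}$, but not by $G_{K_j}$. Let $j < j'$. By Lemma \ref{lem_fixed}, the group $G_{K_{j'}} \subseteq G_{K_{j+1}}$ fixes the component of $\Psi_j\sigma$ pointwise. Hence this component does not contain $\Psi_{j'}\sigma$.
\end{proof}

\subsection{Faithfulness}
\begin{prop}\label{prop_fixes_sheaves}
Suppose that $\Phi$ preserves the component $\Psi\Sigma$ for every $\Psi \in \Aut\Db(X)$. Let $(S, L)$ be a rigid pair with $S \in |D|$ not defined over $K$, and let $E = i_*L \otimes M$ for some $M \in \Pic(X)$. Then $\Phi^{-1}E$ is a shift of $E$.
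\end{prop}
\begin{proof}
Put $F = \Phi E$. Both $\Phi^{-1}$ and $T_E^k \Phi T_E^{-k}$ preserve $\Sigma$, so
\[
T_E^k T_F^{-k}\sigma = (T_E^k \Phi T_E^{-k}) \Phi^{-1} \sigma \in \Sigma
\]
for every $k$. By Lemma \ref{lem_fixed}, all these stability conditions are fixed by $G_K$. Since $S$ is not fixed by $G_K$, Corollary \ref{corol_support} shows that $E \in \langle F \rangle$. Equivalently, $\Phi^{-1}E \in \langle E \rangle$, and Lemma \ref{lem_thick} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_precise}(ii)]
Let $\mathcal{R} \subseteq |D|$ be the set of surfaces which belong to a rigid pair and are not defined over $K$. It is Zariski dense by Theorem \ref{thm_irrational}.

We first show that $\Phi$ is a standard autoequivalence. Let $x \in X$ be a closed point, and choose a rigid pair $(S, L)$ with $S \in \mathcal{R}$ and $x \notin S$. By Proposition \ref{prop_fixes_sheaves}, for every $M \in \Pic(X)$ we have
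\[
\RHom(i_*L \otimes M, \Phi\OO_x) \cong \RHom(\Phi^{-1}(i_*L \otimes M), \OO_x) = 0 .
\]
Letting $M$ run through the powers of an ample line bundle, we find that $\mathrm{R}\mathcal{H}om(i_*L, \Phi\OO_x) = 0$. So the support of $\Phi\OO_x$ does not meet $S$. As $S$ is ample, this support is finite.

The object $\Phi\OO_x$ is simple and has no negative self-extensions, so it is a shifted skyscraper sheaf \cite[Lemma 4.5]{Huy}. This holds for every $x$. By \cite[Corollaries 6.14 and 5.23]{Huy}, the shift does not depend on $x$, and
\[
\Phi \cong M_0 \otimes \alpha_*(-)[n]
\]
for some $\alpha \in \Aut(X)$, $M_0 \in \Pic(X)$ and $n \in \ZZ$.

By Proposition \ref{prop_fixes_sheaves} again, $\alpha(S) = S$ for every $S \in \mathcal{R}$. Thus $\alpha$ acts on $|D|$ and fixes a Zariski dense subset, so it acts trivially on $|D|$. Since $D$ is very ample, $\alpha$ is the identity.

The same proposition now gives $L \otimes M_0|_S \cong L$ for a rigid pair with $S \in \mathcal{R}$. The restriction $\Pic(X) \to \Pic(S)$ is injective, by the Lefschetz hyperplane theorem and the vanishing of $\coh^1(X, \OO_X)$. Hence $M_0$ is trivial, and $\Phi \cong [n]$.
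\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Apply Theorem \ref{thm_precise} to a stability condition provided by Theorem \ref{thm_exist}.
\end{proof}

\subsection{Products}
\begin{proof}[Proof of Theorem \ref{thm_product}]
By Theorem \ref{thm_exist}, there is an arithmetic $\sigma \in \Stab(X \times Y)$. Choose an adapted field $K$ large enough that $X$, $Y$, the product decomposition and $\OO_X(D)$ are defined over $K$. Let $(S, L)$ be a rigid pair with $S$ not defined over $K$, and put $E = i_*L$. The external product of the kernel of $T_E$ with the diagonal of $Y$ defines an autoequivalence $\Theta$ of $\Db(X \times Y)$, which satisfies $\Theta(B \boxtimes C) \cong T_E B \boxtimes C$.

We claim that the stability conditions $\Theta^m\sigma$, for $m \in \ZZ$, lie in distinct components. If not, then $\Theta^m$ preserves the component of $\sigma$ for some $m \geq 1$. By Lemma \ref{lem_fixed}, the group $G_K$ then fixes $\tau_k := \Theta^{mk}\sigma$ for all $k \geq 0$. Now
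\[
\phi^+_{\tau_k}(\OO_{(x,y)}) = \phi^+_\sigma(T_E^{-mk}\OO_x \boxtimes \OO_y).
\]
This is independent of $k$ if $x \notin S$. If $x \in S$ it tends to infinity, because by \eqref{eq_shift}
\[
\RHom(E \boxtimes \OO_Y, T_E^{-mk}\OO_x \boxtimes \OO_y) \cong \RHom(E, \OO_x)[2mk].
\]
So $S \times Y$ is preserved by $G_K$, which contradicts the choice of $S$.
\end{proof}

\appendix
\section{Appendix}
\subsection{Primes at which Frobenius is not nilpotent}
The following lemma is known. The argument goes back to Ogus \cite[\S 2]{Ogu}, see also \cite{BZ}. We include it in the form used in Section \ref{sec_mixed}.

\begin{lemma}\label{lem_ogus}
Let $A$ be a smooth $\ZZ$-algebra which is a domain. Let $S \to \Spec A$ be a smooth projective family of geometrically connected surfaces, with $\coh^1(\OO) = 0$ on every fibre and $\coh^2(\OO) \neq 0$ on the generic fibre. Then there is a point $z \in \Spec A$ with residue field $\FF_p$, for some prime $p$, such that Frobenius is not nilpotent on $\coh^2(S_z, \OO)$.
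\end{lemma}
\begin{proof}
Let $b$ be the second Betti number of the fibres, and choose a prime $l > 2b$. Let $V$ be the local system on $\Spec A[1/l]$ with stalks $\coh^2(S_{\bar z}, \ZZ_l(1))$ modulo torsion. A point of a cover with prime residue field maps to a point of $\Spec A$ with the same residue field. We may therefore replace $A$ by a connected finite étale cover of $A[1/l]$ on which $V/lV$ is trivial.

Suppose that the lemma fails. Let $z$ be a point with residue field $\FF_p$, and let $a_z$ be the trace of geometric Frobenius on $\coh^2(S_{\bar z}, \QQ_l)$. The first and third Betti numbers vanish, so
\[
\# S_z(\FF_p) = 1 + a_z + p^2 .
\]
In particular $a_z \in \ZZ$, and $|a_z| \leq bp$ by \cite{Del}. On the other hand, Fulton's formula \cite{Ful} gives
\[
\# S_z(\FF_p) \equiv \sum_i (-1)^i \tr\big(\Fr \mid \coh^i(S_z, \OO)\big) = 1 \pmod p .
\]
Hence $a_z/p$ is an integer in $[-b, b]$. It is the trace of Frobenius on $V$, so it is congruent to $b$ modulo $l$. As $l > 2b$, it equals $b$.

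By the Chebotarev density theorem \cite[Chapter 9]{Serre}, the conjugates of the Frobenius elements at points with prime residue field are dense in $\pi_1(\Spec A)$. So $V \otimes \QQ$ has constant trace $b$, and its semisimplification is trivial. Now specialize to a point of $\Spec A$ with values in a number field, and restrict to a decomposition group above $l$. All Hodge--Tate weights of $\coh^2(\QQ_l(1))$ of the fibre are then zero. By the Hodge--Tate decomposition \cite{Fal}, this contradicts $\coh^2(\OO) \neq 0$.
\end{proof}

\end{document}
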